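\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{not-dfn}[thm]{Notation-Definition}
\newtheorem{not-set}[thm]{Notation-Setting}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\oK}{\overline{K}}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\jac}{jac}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}

\title[Tate's smoothness criterion in higher dimensions]{On Jacobian numbers and Tate's smoothness criterion for varieties of arbitrary dimension}
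\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Tate, a regular projective curve over a field of characteristic $p$ is smooth when $p$ is large compared with its genus. We extend this criterion to every dimension. Let $X$ be a regular projective variety of dimension $n$ whose canonical divisor is ample. We prove that the Jacobian number of $X$ is at most $c(n)K_X^n$, where $c(n)$ is an explicit constant depending only on $n$. Since this number is a multiple of $p$, the variety $X$ is smooth if $p>c(n)K_X^n$. The linear dependence on $K_X^n$ is optimal. We also prove that a regular projective variety whose canonical divisor is only nef and big is smooth if $p$ exceeds a bound depending on $n$ and $K_X^n$. These results give generic smoothness theorems for fibrations of general type in positive characteristic.
\end{abstract}

\maketitle
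\setcounter{section}{-1}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $K$ be a field of characteristic $p>0$ and $X$ a regular projective variety of dimension $n\geq1$ over $K$. The basic example is the generic fiber of a fibration between smooth varieties. When $K$ is imperfect, $X$ need not be smooth, and one would like to bound the primes for which this happens by numerical invariants of $X$. For curves, the answer comes from Tate's genus change theorem \cite{Tat}: a regular geometrically integral curve of genus $g$ is smooth if
$$p>2g+1=\deg K_X+3.$$
Patakfalvi and Waldron extended the divisibility in Tate's theorem to all dimensions, and they deduced the smoothness of regular del Pezzo surfaces for $p\geq11$ (\cite{PW}). Surfaces with nef anticanonical divisor are studied in \cite{WZ}. Nagamachi and Takamatsu refined the theorems of \cite{Tat} and \cite{PW}, and they showed that the Jacobian number of a curve is $2p/(p-1)$ times its first genus change (\cite{NT}).

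The conductors treated in \cite{PW} and \cite{NT} detect the failure of smoothness in codimension $1$. In this paper, we control the non-smooth locus in every codimension. For an ample divisor $A$, write $\jac_A(X)$ for the sum of the $A$-degrees of the irreducible components of the non-smooth locus, each counted with the colength of the Jacobian ideal (cf.\,Notation-Definition \ref{jacdef}). For a geometrically integral curve, this is the sum of the Jacobian numbers of \cite{IIL} and \cite{NT}.

\begin{thm}[See Theorem \ref{main1} for the value of $c(n)$]\label{intro1}
There is an explicit constant $c(n)$, depending only on $n$, with the following property. If $A$ is an ample divisor on $X$ such that $A-K_X$ is nef, then $\jac_A(X)$ is a multiple of $p$ and
$$\jac_A(X)\leq c(n)A^n.$$
Hence $X$ is smooth over $K$ if $p>c(n)A^n$. In particular, if $K_X$ is ample and $p>c(n)K_X^n$, then $X$ is smooth over $K$.
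\end{thm}

We make no assumption on $[K:K^p]$ or on the singularities of $X_{\oK}$. The bound is linear in the canonical volume, as Tate's bound is, and this order of growth is optimal in every dimension (cf.\,Section \ref{eg}). If $K_X\equiv0$, the theorem applies to every ample divisor $A$.

Next, we consider minimal models of general type. The non-smooth locus may then lie on subvarieties of canonical degree $0$, and no ample divisor of controlled degree is given. Nevertheless, the canonical volume still bounds the characteristic.

\begin{thm}[cf.\,Theorem \ref{main2}]\label{intro2}
For all positive integers $n$ and $v$, there is an integer $p_0(n,v)$ with the following property. If $K_X$ is nef and big, $K_X^n\leq v$, and $p>p_0(n,v)$, then $X$ is smooth over $K$.
\end{thm}

Without nefness, the volume gives no such bound (cf.\,Section \ref{eg}). Applying the two theorems to generic fibers, we obtain the following.

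\begin{cor}\label{introcor}
Let $f\colon\mathcal X\to S$ be a projective surjective morphism of smooth varieties over a field of characteristic $p$. Suppose that the generic fiber $X$ has dimension $n\geq1$. Then $f$ is smooth over a dense open subset of $S$ in each of the following cases:
\begin{enumerate}
\item $K_X$ is ample and $p>c(n)K_X^n$.
\item $K_X$ is nef and big and $p>p_0(n,K_X^n)$.
\end{enumerate}
\end{cor}

Semipositivity theorems in characteristic $p$, such as those of \cite{Pat}, assume that general fibers have mild singularities. Corollary \ref{introcor} gives a numerical condition which guarantees this assumption.

We note the limits of these results. The constant $c(n)$ is very large, and our proof does not compute $p_0(n,v)$. When $K_X\equiv0$, we do not decide whether a bound independent of $A$ exists.

We now explain the proofs. By B\'ezout's theorem, Theorem \ref{intro1} follows once the Jacobian ideal is generated in a degree bounded in terms of $n$. For this we need a bounded very ample multiple of $A$ (Proposition \ref{va}). For Theorem \ref{intro2}, we need a bounded birational multiple of $K_X$ (Proposition \ref{bir}). Bounds of this kind for smooth surfaces go back to \cite{Ek}. We know of no published reference in higher dimensions (cf.\,\cite[Introduction]{Ro}), so we give complete proofs.

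These two proofs use several earlier ideas. Castelnuovo--Mumford regularity is combined with the Frobenius trace as in \cite{Kee} and \cite{Tan} (see also \cite{Sm}). Sections are produced from Seshadri constants as in \cite{MS} and \cite{CTX}. Base loci are cut down one dimension at a time as in \cite{Kol}. Improving a very ampleness bound by iteration is an idea of \cite{Dem}; here the improvement comes from an elementary statement on Segre varieties (Lemma \ref{key}).

To prove Theorem \ref{intro2}, we spread out the minimal model program of \cite{BCHM} from characteristic $0$, in the spirit of \cite{CTW} (see \cite{MST} for the boundedness of minimal models in characteristic $0$). The difficulty is that Picard numbers can jump in every characteristic, so that new minimal models could appear. We exclude this by using $\ell$-adic cohomology, and then apply Theorem \ref{intro1}.

The paper is arranged as follows. In Section \ref{jacsec}, we define Jacobian numbers in any dimension. In Section \ref{keysec}, we prove the lemma on Segre varieties. In Section \ref{amplesec}, we prove Theorem \ref{intro1}. In Section \ref{birsec}, we study multiples of nef and big divisors. In Section \ref{minsec}, we prove Theorem \ref{intro2}. In Section \ref{eg}, we give examples.

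\subsection*{Notation}
A variety over a field $K$ is an integral separated scheme of finite type over $K$, and a curve is a variety of dimension $1$. We write $\oK$ for an algebraic closure of $K$. Intersection numbers are computed over $K$. Divisors are Cartier unless otherwise stated, and we use the same symbol for a divisor and its line bundle. For a vector space $W$, we write $\PP(W)$ for the space of its one-dimensional quotients. We write $F$ for the absolute Frobenius morphism and put $q=p^e$. For an ideal $I$, the ideal generated by the $q$-th powers of its elements is denoted by $I^{[q]}$.

We often use Fujita's vanishing theorem, which holds in every characteristic (\cite[Theorem 1.4.35 and Remark 1.4.36]{Laz}). It says that, for a coherent sheaf $\cF$ and an ample divisor $H$ on a projective scheme, there is $l_0$ such that $\cF(lH+P)$ has no higher cohomology for all $l\geq l_0$ and all nef $P$. After $l_0$ is enlarged, these sheaves are also globally generated.

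\section{Jacobian numbers in higher dimensions}\label{jacsec}
In this section, we define Jacobian numbers and prove their elementary properties. Let $X$ be a regular projective variety of dimension $n\geq1$ over a field $K$ of characteristic $p$. Then $X$ is a local complete intersection over $K$, and its dualizing sheaf $\omega_X=\cO_X(K_X)$ is invertible.

\begin{not-dfn}\label{jacdef}
We write $\cJ$ for the Fitting ideal $\mathrm{Fitt}_n\,\Omega^1_{X/K}$. Its zero set is the locus where $X$ is not smooth over $K$. For an ample divisor $A$, we put
$$\jac_A(X):=\sum_Z\length(\cO_{X,Z}/\cJ\cO_{X,Z})\,(A^{\dim Z}\cdot Z),$$
where $Z$ ranges over the irreducible components of this locus. The case $Z=X$ is allowed. Thus $X$ is smooth if and only if $\jac_A(X)=0$.
\end{not-dfn}

\begin{lem}[cf.\,{\cite{Sc}} and {\cite[Proposition 4.4]{IIL}}]\label{div}
Let $Z$ be an irreducible component of the non-smooth locus. Then $p$ divides $D^{\dim Z}\cdot Z$ for every divisor $D$.
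\end{lem}

\begin{proof}
A regular point whose residue field is separable over $K$ is a smooth point (\cite[Tag 00TV]{Stacks}). Hence $Z$ is not geometrically reduced, and all the coefficients of the cycle $[Z_{\oK}]$ are divisible by $p$.
\end{proof}

\begin{lem}\label{gen}
If $L$ is very ample, then $\cJ\otimes\cO_X(K_X+(n+1)L)$ is globally generated.
\end{lem}

\begin{proof}
Embed $X$ into a projective space $\PP$ by $L$. The natural homomorphism $\Omega^n_{\PP}|_X\to\omega_X$ is locally given by the maximal minors of the Jacobian matrix of a regular sequence defining $X$. Its image is therefore $\cJ\omega_X$. Since $\Omega^n_{\PP}(n+1)$ is globally generated, the lemma follows.
\end{proof}

\begin{lem}\label{bezout}
If $M$ is ample and $\cJ\otimes M$ is globally generated, then $\jac_M(X)\leq M^n$.
\end{lem}

\begin{proof}
We may assume that $K$ is infinite, since otherwise $X$ is smooth. We define effective cycles $\alpha_i$ of codimension $i$, starting from $\alpha_0=[X]$. Write $\alpha_i=\sigma_i+\rho_i$, where $\sigma_i$ consists of the components contained in the zero set of $\cJ$. Choose $f_{i+1}\in H^0(\cJ\otimes M)$ which vanishes on no component of $\rho_i$, and put $\alpha_{i+1}=\mathrm{div}(f_{i+1})\cdot\rho_i$. Then
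$$M^n=\sum_{i=0}^nM^{n-i}\cdot\sigma_i+\deg\rho_n.$$
Let $Z$ be a component of the non-smooth locus, of codimension $c$. It is not contained in the support of $\sigma_i$ for $i<c$. Hence $f_1,\ldots,f_c$ is a system of parameters of the regular local ring $\cO_{X,Z}$. The coefficient of $Z$ in $\sigma_c$ is the length of $\cO_{X,Z}/(f_1,\ldots,f_c)$, which is at least the length of $\cO_{X,Z}/\cJ\cO_{X,Z}$.
\end{proof}

\section{Notes on regularity and Segre varieties}\label{keysec}
In this section, we show that a curve on which a certain linear system has few sections lies on a subvariety of small degree.

Let $Y$ be a projective scheme over a field $k$ and $L$ a globally generated line bundle on $Y$. We shall say that a coherent sheaf $\cF$ is \emph{$L$-regular} if $H^i(\cF\otimes L^{-i})=0$ for all $i>0$.

\begin{lem}[Mumford, cf.\,{\cite[Theorem 1.8.5]{Laz}}]\label{koszul}
Suppose that $\cF$ is $L$-regular. Then the following hold:
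\begin{enumerate}
\item $\cF\otimes L$ is $L$-regular.
\item If a subspace $W\subset H^0(L)$ has no base point, then $W\otimes H^0(\cF)\to H^0(\cF\otimes L)$ is surjective.
\item For the morphism $g\colon Y\to\PP(W)$ defined by such a subspace, $g_*\cF$ is globally generated.
\end{enumerate}
\end{lem}

\begin{proof}
The Koszul complex of $W\otimes L^{-1}\to\cO_Y$ is an exact complex of vector bundles. Tensoring it with twists of $\cF$ and taking cohomology, we obtain assertions 1 and 2. They show that the module $\bigoplus_{j\geq0}H^0(\cF\otimes L^j)$ over $\mathrm{Sym}\,W$ is generated in degree $0$, which gives assertion 3.
\end{proof}

\begin{lem}\label{key}
Suppose that $k$ is algebraically closed. Let $\cF$, $W$, and $g$ be as in Lemma \ref{koszul}. Let $C\subset Y$ be a closed curve and $\varphi\colon\cF\otimes k(C)\to k(C)$ a $k(C)$-linear map which is nonzero on $H^0(\cF)$. Write $Q$ for the image of $H^0(\cF\otimes L)$ in $L\otimes k(C)$ under $\varphi$. If $\dim_kQ\leq r$, then $g(C)$ is contained in a closed subvariety of $g(Y)$ of degree at most $2^r$.
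\end{lem}

\begin{proof}
Put $U=H^0(\cF)$. By Lemma \ref{koszul}.2, the map $W\otimes U\to Q$ is surjective, so $\PP(Q)$ is a linear subspace of $\PP(W\otimes U)$. Consider its intersection with the Segre variety,
$$\Lambda:=\PP(Q)\cap(\PP(W)\times\PP(U)).$$
This set is cut out by quadrics in a projective space of dimension less than $r$. By B\'ezout's theorem (\cite[Example 12.3.1]{Ful}), its irreducible components have degree at most $2^r$.

We claim that the first projection maps $\Lambda$ into $g(Y)$. Let $(\lambda,\mu)\in\Lambda$. The functional $\lambda\otimes\mu$ factors through a nonzero functional on $Q$, which kills the image of $(\ker\lambda)\otimes U$. Hence $(\ker\lambda)\otimes U\to Q$ is not surjective. By Lemma \ref{koszul}.2, the subspace $\ker\lambda$ has a base point. This means that $\lambda\in g(Y)$.

Evaluation at a general point $x\in C$ gives a point of $\Lambda$ over $g(x)$. Thus some component $\Lambda'$ of $\Lambda$ has an image $Z\subset g(Y)$ which contains $g(C)$. Let $h_1$ and $h_2$ be the hyperplane classes of the two factors, and put $d=\dim\Lambda'$ and $s=\dim Z$. Since $h_2$ is ample on the fibers of $\Lambda'\to Z$, we have
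$$\deg Z\leq h_1^sh_2^{d-s}\cdot\Lambda'\leq(h_1+h_2)^d\cdot\Lambda'\leq2^r.\qedhere$$
\end{proof}

\section{The case of ample divisors}\label{amplesec}
In this section, we prove Theorem \ref{intro1}. We put
\begin{gather*}
\Gamma=(n+1)^{n+2},\qquad N=2n(n+3)\Gamma,\qquad r=\binom{N+n-1}{n},\\
c(n)=((n+2)2^r+1)^n.
\end{gather*}

\begin{thm}[cf.\,Theorem \ref{intro1}]\label{main1}
Let $X$ be a regular projective variety of dimension $n\geq1$ over a field $K$ of characteristic $p$, and $A$ an ample divisor such that $A-K_X$ is nef. Then $p$ divides $\jac_A(X)$, and $\jac_A(X)\leq c(n)A^n$.
\end{thm}

To apply the results of Section \ref{jacsec}, we need the following.

\begin{prop}\label{va}
In the setting of Theorem \ref{main1}, $aA$ is very ample for every $a\geq2^r$.
\end{prop}

The pair $(X,A)$ descends to a finitely generated subfield of $K$, over which it satisfies the same assumptions. Global generation and very ampleness are unaffected by field extensions. Hence, in the proofs of Proposition \ref{va} and of the three lemmas below, we may pass to a separable closure of this subfield and to a connected component. Thus we assume there that $K$ is separably closed and $[K:K^p]<\infty$.

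Then $F$ is finite, and it is flat since $X$ is regular. Fix an isomorphism $F_*K\simeq\mathrm{Hom}_K(F_*K,K)$ of $F_*K$-modules. For every divisor $B$, duality gives a surjective trace map
$$T^e\colon F^e_*\cO_X(K_X+qB)\to\cO_X(K_X+B).$$
It satisfies $T^e(f^qs)=fT^e(s)$.

\begin{lem}[cf.\,\cite{Kee} and \cite{Tan}]\label{keeler}
Let $L$ and $H$ be ample divisors on $X$, and suppose that $L$ is globally generated. Put $\cF=F^e_*\cO_X(K_X+q(nL+H))$ with $e\gg0$.
\begin{enumerate}
\item $\cF$ is $L$-regular and globally generated. Hence $K_X+nL+H$ is globally generated.
\item $K_X+(n+1)L+H$ is very ample.
\end{enumerate}
\end{lem}

\begin{proof}
The $L$-regularity follows from Serre vanishing. The morphism $g$ defined by $|L|$ is finite, so assertion 1 follows from Lemma \ref{koszul}.3.

To show assertion 2, we extend scalars to $\oK$. Let $\xi\subset X_{\oK}$ be a subscheme of length at most $2$. Its scheme-theoretic image $\xi'$ under $g$ also has length at most $2$. Since $g_*\cF$ is globally generated and $\cO(1)$ is very ample, $H^0(\cF\otimes L)$ surjects onto
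$$H^0((g_*\cF)(1)|_{\xi'})=H^0((\cF\otimes L)|_{g^{-1}\xi'}).$$
This space surjects onto the restriction of $K_X+(n+1)L+H$ to $\xi$ by the trace map.
\end{proof}

In the next two lemmas, we fix an integer $a>2^r$ such that $aA$ is very ample.

\begin{lem}\label{seshadri}
Let $Z\subset X_{\oK}$ be a closed subvariety and $z$ a smooth closed point of $Z$. Every closed curve $C\subset Z$ through $z$ satisfies
$$A\cdot C\geq\frac{N}{(n+3)a}\mult_zC.$$
\end{lem}

\begin{proof}
Put $L=aA$ and $M=K_X+(n+2)L$. Let $\cF$ be the base change to $\oK$ of the sheaf in Lemma \ref{keeler} for $H=L$. Every positive-dimensional subvariety of $X_{\oK}$ has $L$-degree at least $a>2^r$. By Lemma \ref{key}, applied to the trace map, the image of $H^0(X_{\oK},M)$ in $H^0(C,M|_C)$ has dimension greater than $r$.

Vanishing on $Z$ to order at least $N$ at $z$ imposes at most $r$ linear conditions. Hence some section of $M|_Z$ vanishes to order at least $N$ at $z$ and is nonzero on $C$. This gives $M\cdot C\geq N\mult_zC$. Since $(n+3)aA-M=aA-K_X$ is nef, the lemma follows.
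\end{proof}

\begin{lem}\label{cut}
Put $b_0=\lfloor n(n+3)a/N\rfloor+1$. Let $b$ be a positive integer and $Z$ an irreducible component of $\Bs|bA|$. Then $Z\not\subset\Bs|mA|$ for every $m\geq nb+b_0+2$.
\end{lem}

\begin{proof}
Put $B=mA-K_X$. Then $H:=B-(nb+b_0)A$ is ample. Let $\eta$ be the generic point of $Z$, and put $R=\cO_{X,\eta}$ and $c=\dim R$. We fix trivializations of $A$ and $K_X$ at $\eta$. Since $K$ is infinite, there are sections $f_1,\ldots,f_c\in H^0(bA)$ which form a system of parameters of $R$. Put $I=(f_1,\ldots,f_c)R$, and let $Z'\subset X$ be the scheme-theoretic closure of $\Spec R/I$.

First, we show the following for $e\gg0$ and all $0\leq j\leq nq$:
\begin{equation}\label{claim}
\text{$H^0(X,K_X+qB-jbA)$ generates $R/I$ as a module over $R^q$.}
\end{equation}
Here, $R^q$ is the subring of $q$-th powers. Write
$$G:=K_X+qB-jbA=qb_0A+G',\qquad G'=K_X+qH+(nq-j)bA.$$
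Let $\overline Z$ be the variety $(Z_{\oK})_{\mathrm{red}}$, $\cI$ its ideal in $X_{\oK}$, and $z$ a smooth closed point of $\overline Z$. Fix $t$ such that $\cI^t$ vanishes on $Z'_{\oK}$.

If $\dim\overline Z>0$, the Seshadri constant of $b_0A|_{\overline Z}$ at $z$ is greater than $n$ by Lemma \ref{seshadri}. By Serre vanishing on the blow-up of $\overline Z$ at $z$ and on $X_{\oK}$, the sections of $qb_0A$ on $X_{\oK}$ surject onto $\cO_{\overline Z}/\fm_z^{nq}$ for $e\gg0$. This also holds if $\dim\overline Z=0$. Hence these sections surject onto $\cO_{\overline Z}/\fm_z^{[q]}$.

By Fujita's theorem, the sheaves $\cI^i\otimes G'$ with $0\leq i<t$ are globally generated for $e\gg0$, uniformly in $j$. Filter $\cO_{Z'_{\oK}}/\fm_z^{[q]}$ by the powers of $\cI$. Each graded piece is a module over $\cO_{\overline Z}/\fm_z^{[q]}$, so it is spanned by products of sections of $\cI^i\otimes G'$ and of $qb_0A$. Therefore
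$$H^0(X_{\oK},G)\to G\otimes\cO_{Z'_{\oK}}/\fm_z^{[q]}$$
is surjective. The target is a geometric fiber of $\Phi_*(G|_{Z'})$, where $\Phi\colon Z'\to Z'^{(q)}$ is the relative Frobenius morphism over $K$. By Nakayama's lemma, $H^0(X,G)$ generates $\Phi_*(G|_{Z'})$ at the generic point. In other words, it generates $R/I$ over the subring generated by $K$ and $R^q$. Since $H^0(X,G)$ is a $K$-vector space, (\ref{claim}) follows.

Next, we construct a section of $mA$. Let $\tau\colon R\to\kappa(\eta)$ be the composite of $T^e$ at $\eta$ and the residue map. It is surjective and kills $f_i^qR$ for every $i$. Choose a monomial $f^\alpha=\prod f_i^{\alpha_i}$ of maximal degree $j$ such that $\tau(f^\alpha R)\neq0$. Then $j\leq nq$. By maximality, $s\mapsto\tau(f^\alpha s)$ induces a nonzero additive map $\psi\colon R/I\to\kappa(\eta)$, and $\psi(h^qs)=h\psi(s)$ for $h\in R$. By (\ref{claim}), there is $s\in H^0(X,G)$ with $\psi(s)\neq0$. Then $T^e(f^\alpha s)$ is a section of $K_X+B=mA$ which does not vanish at $\eta$.
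\end{proof}

\begin{proof}[Proof of Proposition \ref{va}]
All large multiples of $A$ are very ample. Hence it suffices to show that $(a-1)A$ is very ample whenever $aA$ is very ample and $a>2^r$.

For $b\geq b_0+2$, the set $\Bs|(n+1)bA|$ is contained in $\Bs|bA|$, and it contains no component of $\Bs|bA|$ by Lemma \ref{cut}. Repeating this $n+1$ times, we see that $(n+1)^{n+1}(b_0+2)A$ is globally generated. Since $2A-K_X$ is ample, Lemma \ref{keeler}.2 shows that $mA$ is very ample for all $m\geq\Gamma(b_0+2)+2$. We have $b_0\leq a/(2\Gamma)+1$ and $a>N\geq6\Gamma+6$. Therefore
$$\Gamma(b_0+2)+2\leq\frac a2+3\Gamma+2\leq a-1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Now $K$ is arbitrary again. The divisibility follows from Lemma \ref{div}. Put $L=2^rA$ and $M=K_X+(n+2)L$. By Proposition \ref{va} and Lemma \ref{gen}, $\cJ\otimes M$ is globally generated. By Lemma \ref{keeler}.1, $M-L$ is nef, and hence so is $M-A$. Moreover, $((n+2)2^r+1)A-M=A-K_X$ is nef. By Lemma \ref{bezout}, we obtain
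$$\jac_A(X)\leq\jac_M(X)\leq M^n\leq c(n)A^n.\qedhere$$
\end{proof}

\section{Multiples of nef and big divisors}\label{birsec}
In this section, we prove the birational boundedness which we need in Section \ref{minsec}.

Let $Y$ be a normal projective variety of dimension $n\geq1$ over an algebraically closed field $k$ of characteristic $p$. Let $A$ be a nef and big divisor on $Y$, and suppose that an injection $\omega_Y\hookrightarrow\cO_Y(A)$ is given. We shall say that a space of sections is \emph{birational} if it defines a map which is birational onto its image.

\begin{prop}\label{bir}
There is an integer $b(n)$, depending only on $n$, such that $H^0(Y,\omega_Y(bA))$ is birational for some $1\leq b\leq b(n)$.
\end{prop}

Unlike in Section \ref{amplesec}, the system $|aA|$ may have base points, so its image could contain curves of small degree. Lemma \ref{moving} deals with this problem.

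\begin{not-set}\label{birset}
Let $a$ be a positive integer such that $W=H^0(Y,aA)$ is birational. Let $Y'$ be the normalization of the graph of the associated map, with projections $\pi\colon Y'\to Y$ and $g\colon Y'\to\PP(W)$. Put $L=g^*\cO(1)$, and write $A$ also for $\pi^*A$. Since $aA-L$ is effective and $\pi_*\omega_{Y'}\subset\omega_Y$, we have
\begin{equation}\label{incl}
H^0(Y',\omega_{Y'}(bA+jL))\subset H^0(Y,\omega_Y((b+ja)A))\subset H^0(Y,(b+ja+1)A).
\end{equation}
By Kodaira's lemma and Fujita's theorem, there is an effective divisor $E$ on $Y'$ with the following properties for all $j\gg0$: the divisor $jA-E$ is ample and globally generated, and $\omega_{Y'}(jA-E+P)$ has no higher cohomology for any nef $P$. Hence, for $b\geq1$ and $e\gg0$, the sheaf
$$\cF_b:=F^e_*(\omega_{Y'}(-E))\otimes\cO_{Y'}(bA+nL)$$
is $L$-regular. It has a trace map $T^e\colon\cF_b\to\omega_{Y'}(bA+nL)$.

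Fix a dense smooth open subset $Y^\circ\subset Y'\setminus E$ over whose images $\pi$ and $g$ are isomorphisms. We also require that $L\to\cO(aA)$ and $\omega_Y\to\cO(A)$ are isomorphisms on $Y^\circ$. By Lemma \ref{koszul}.3, the space $T^e(H^0(\cF_b))$ generates $\omega_{Y'}(bA+nL)$ on $Y^\circ$.
\end{not-set}

\begin{lem}\label{moving}
We work under Notation-Setting \ref{birset}, and put $a_1=(n+2)a+1$.
\begin{enumerate}
\item $H^0(Y,\omega_Y((n+2)aA))$ is birational. Hence so is $H^0(Y,a_1A)$.
\item There is a dense open subset of $Y$ such that $|a_1A|$ maps every closed curve meeting it onto a curve of degree at least $a$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $V_e=T^e(H^0(\cF_a\otimes L))$. It contains $W\cdot u$ for a nonzero section $u$. Assertion 1 follows from this and (\ref{incl}).

Shrink $Y^\circ$ so that $|a_1A|$ embeds it. Let $C\subset Y'$ be a closed curve through a point $y\in Y^\circ$, and $\nu\colon\widetilde C\to C$ its normalization. We have $A\cdot C\geq1$ since $C\not\subset E$. Take $e\gg0$ such that $q>E\cdot C$.

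General sections $w_0,\ldots,w_n\in W$ are nonzero at $y$ and define a morphism $Y'\to\PP^n$ which is \'etale at $y$. Let $\theta\in H^0(\omega_{Y'}((n+1)L))$ be the pullback of the standard generator of $\omega_{\PP^n}(n+1)$. For $\sigma\in V_e$, the quotient $\sigma/\theta$ is a rational section of $aA$ which is regular at $y$. We claim that
\begin{equation}\label{order}
\min_{\sigma\in V_e}\ord_P\nu^*(\sigma/\theta)\leq0\qquad\text{for every closed point }P\in\widetilde C.
\end{equation}
The moving part of $V_e$ on $\widetilde C$ has degree equal to $aA\cdot C$ minus the sum of these minima. Hence (\ref{order}) shows that this degree is at least $a$, and assertion 2 follows from (\ref{incl}).

To prove (\ref{order}), we may assume that $w_0(\nu(P))\neq0$. Put $x_i=w_i/w_0$ and $dx=dx_1\wedge\cdots\wedge dx_n$, so that $\theta=\pm w_0^{n+1}dx$. Choose a section $s$ of $qaA-E$ which does not vanish at $\nu(P)$. As a section of $qaA$, it satisfies $\ord_P\nu^*s\leq E\cdot C<q$. Since $x_1,\ldots,x_n$ is a $p$-basis of $k(Y)$, the local formula for the Cartier operator gives
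$$s=\sum_{0\leq\alpha_i<q}x^\alpha s_\alpha^q,\qquad s_\alpha=\frac{T^e(x^{\alpha'}s\,dx)}{dx},\qquad\alpha'_i=q-1-\alpha_i.$$
The rational sections $s_\alpha$ of $aA$ are regular at $y$, and the functions $x_i$ are regular at $\nu(P)$. Hence $\ord_P\nu^*s_\alpha\leq0$ for some $\alpha$.

For $j\gg0$, the element $w_0^{qj}x^{\alpha'}s\,dx$ is a global section of $\cF_a\otimes L^{j-n}$. By Lemma \ref{koszul}, its trace $w_0^js_\alpha\,dx$ lies in $W^{j-n-1}\cdot V_e$. Thus $s_\alpha=\sum_ih_i\sigma_i/\theta$, where $\sigma_i\in V_e$ and the functions $h_i$ are regular at $\nu(P)$. This proves (\ref{order}).
\end{proof}

\begin{lem}[cf.\,\cite{MS}]\label{jets}
Let $b$ be a positive integer. Suppose that $bA\cdot C\geq2(n+2)\mult_yC$ for every closed point $y$ of a dense open subset of $Y$ and every closed curve $C$ through $y$. Then $H^0(Y,(b+1)A)$ is birational.
\end{lem}

\begin{proof}
Write $dA\sim H+D$ with $H$ ample and $D$ effective. Let $y_1,y_2\notin D$ be distinct smooth points of the given open subset. Let $\mu$ be the blow-up of these two points and $G$ its exceptional divisor. By the assumption, $\mu^*(bA)-(n+2)G$ is the average of two nef divisors.

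Choose $t$ such that $t\mu^*H-G$ is ample. By Fujita's theorem, there is $l>0$ such that $\mu^*\omega_Y\otimes\cO(l(t\mu^*H-G)+P)$ has no higher cohomology for any nef $P$. Put $l'=ltd$ and take
$$P=(q-l')(\mu^*(bA)-(n+2)G)+l'(b-1)\mu^*A.$$
We find that the sections of $\omega_Y(qbA-ltD)$ realize all pairs of germs at $y_1$ and $y_2$ modulo $\fm_{y_i}^{l+(n+2)(q-l')}$. For $e\gg0$, this exponent is at least $(n+1)q$, and $\fm_{y_i}^{(n+1)q}\subset(\fm_{y_i}^2)^{[q]}$. Applying $T^e$, we see that the sections of $\omega_Y(bA)$ realize all pairs of germs modulo $\fm_{y_i}^2$. Hence they separate points and tangent vectors on a dense open subset.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bir}]
Put $N'=4(n+2)(n+3)^2$ and $r'=\binom{N'+n-1}{n}$. Let $a$ be the least positive integer such that $H^0(Y,aA)$ is birational. By Lemma \ref{moving}.1, it suffices to show that $a\leq2^{r'}$.

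Suppose that $a>2^{r'}$. We use Notation-Setting \ref{birset} with $a_1$ in place of $a$, and shrink $Y^\circ$ so that it lies in the open subset of Lemma \ref{moving}.2. Let $y\in Y^\circ$. No positive-dimensional subvariety of $g(Y')$ of degree at most $2^{r'}$ passes through $g(y)$. Indeed, cutting such a subvariety by hyperplanes through $g(y)$ would give a curve of degree less than $a$ through $g(y)$.

Let $C$ be a closed curve through $y$, and put
$$a_2=(n+1)a_1+2\leq(n+3)^2a.$$
By Lemma \ref{key} for $\cF_1$ and by (\ref{incl}), the restriction of $H^0(Y,a_2A)$ to $C$ has dimension greater than $r'$. Hence some section of $a_2A$ vanishes to order at least $N'$ at $y$ and is nonzero on $C$. It follows that $aA\cdot C\geq4(n+2)\mult_yC$. By Lemma \ref{jets}, $H^0(Y,(\lceil a/2\rceil+1)A)$ is birational. This contradicts the minimality of $a$.
\end{proof}

\section{The case of minimal models}\label{minsec}
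In this section, we prove the second main theorem.

\begin{thm}[cf.\,Theorem \ref{intro2}]\label{main2}
Let $n$ and $v$ be positive integers. There is an integer $p_0(n,v)$ such that, over any field $K$ of characteristic $p>p_0(n,v)$, every regular projective variety $X$ of dimension $n$ with $K_X$ nef and $0<K_X^n\leq v$ is smooth.
\end{thm}

Passing to a separable closure and to a connected component, we may assume that $K$ is separably closed. We also assume that $p>v$.

\begin{lem}\label{hyp}
$X$ is birational over $K$ to a geometrically integral hypersurface in $\PP^{n+1}_K$ of degree at most $(b(n)+1)^nv$.
\end{lem}

\begin{proof}
Since $p$ does not divide $K_X^n$, Lemma \ref{div} shows that $X$ is generically smooth. Hence $X_{\oK}$ is integral. Let $\nu\colon Y\to X_{\oK}$ be the normalization, and put $A=\nu^*K_X$. Duality gives injections $\omega_Y\subset\cO_Y(A)$ and $\nu_*\omega_Y\subset\omega_{X_{\oK}}$. By Proposition \ref{bir}, $H^0(X,mK_X)$ is birational for some $m\leq b(n)+1$. Since $K_X$ is nef, the image has degree at most $m^nv$. As $K$ is infinite, a general linear projection over $K$ gives the desired hypersurface.
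\end{proof}

Next, we collect the facts in characteristic $0$ which we use. Let $W$ be a smooth projective variety of general type over an algebraic closure of a finitely generated field over $\Q$. By \cite[Corollaries 1.1.1 and 1.1.5]{BCHM}, $W$ has a canonical model $V$ and only finitely many $\Q$-factorial terminal minimal models $W\dashrightarrow W_i$ $(1\leq i\leq s)$. Each $W_i$ has a crepant birational morphism to $V$. After blowing up $W$, we may assume that the maps $W\to W_i$ are morphisms. Write $f$ for the morphism $W\to V$. For a $\Q$-divisor $G$ on $W$, write $G_i$ for its pushforward to $W_i$.

\begin{lem}\label{char0}
The following hold:
\begin{enumerate}
\item $H^2(W,\Q_\ell(1))$ is spanned by $f^*H^2(V,\Q_\ell(1))$ and the classes of divisors.
\item The nef cone of $W_i$ over $V$ is spanned by finitely many divisors which are globally generated over $V$. In particular, $W_i$ has only finitely many extremal contractions over $V$.
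\item For every $\Q$-divisor $G$ on $W$, there is $i$ such that either $G_i$ is nef over $V$, or $G_i$ is negative on the curves contracted by a divisorial extremal contraction of $W_i$ over $V$.
\end{enumerate}
\end{lem}

\begin{proof}
For assertion 1 (cf.\,\cite[\S12.1]{KM1}), we may work with singular cohomology over $\mathbb C$. The variety $V$ has rational singularities, which are Du Bois by \cite{Kov}. Hence $H^2(V,\mathbb C)\to H^2(V,\cO_V)=H^2(W,\cO_W)$ is surjective. A Hodge substructure of $H^2(W,\Q)$ complementary to $f^*H^2(V,\Q)$ is therefore of type $(1,1)$. It is spanned by divisors by the Lefschetz $(1,1)$-theorem.

Since $W_i\to V$ is birational, every $\Q$-divisor on $W_i$ is big over $V$ and $\Q$-linearly equivalent over $V$ to an effective one. Since $K_{W_i}$ is trivial over $V$, a small positive multiple of any $\Q$-divisor is thus equivalent over $V$ to $K_{W_i}+\Delta$ for a klt pair $(W_i,\Delta)$. Applying this to an anti-ample divisor, we obtain assertion 2 from the cone theorem and the base point free theorem.

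Applying it to $G_1$, we can run a $G_1$-minimal model program with scaling over $V$, which terminates by \cite[Corollary 1.4.2]{BCHM}. Every step before the first divisorial contraction is a flop, so it leads to one of the $W_i$. This proves assertion 3.
\end{proof}

Let $\mathcal H$ be the scheme of finite type over $\Z$ which parametrizes the geometrically integral hypersurfaces in $\PP^{n+1}$ of degree at most $(b(n)+1)^nv$. We shall say that $X$ \emph{belongs to} a subscheme $T\subset\mathcal H$ if $X$ is birational over $K$ to the hypersurface given by some $t\in T(K)$.

\begin{prop}\label{stratum}
Let $T\subset\mathcal H$ be an integral closed subscheme which dominates $\Spec\Z$. Then there are a dense open subset $T^\circ\subset T$ and an integer $d$ with the following property: every $X$ as above which belongs to $T^\circ$ has an ample divisor $A$ such that $A-K_X$ is nef and $A^n\leq d$.
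\end{prop}

\begin{proof}[Proof of Theorem \ref{main2} (assuming Proposition \ref{stratum})]
By Noetherian induction, $\mathcal H$ is the union of finitely many sets $T^\circ$ as in Proposition \ref{stratum} and of a closed subset which lies over finitely many primes. By Lemma \ref{hyp}, $X$ belongs to one of the $T^\circ$ if $p$ is not among these primes. By Theorem \ref{main1}, $X$ is then smooth as soon as $p$ exceeds the finitely many numbers $c(n)d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stratum}]
We may shrink $T$. Since $K$ is separably closed, we may also replace $T$ by a finite \'etale cover. Thus any finite amount of data on the geometric generic fiber can be spread out over $T$. Let $W$ be a smooth projective model of the geometric generic hypersurface. We spread it out to a smooth projective family whose fiber $W_t$ is birational over $\kappa(t)$ to the hypersurface given by $t$.

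First, suppose that $W$ is not of general type. Let $H$ be very ample on $W$. By the continuity of the volume, there is a rational number $\tau>0$ such that $0<\vol(K_W+\tau H)<1$. By \cite[Theorem 1.2]{BCHM}, after blowing up $W$ and pulling back $H$, we have a birational morphism $h$ onto a normal projective variety and a relation
$$K_W+\tau H\sim_{\Q}h^*P+E,$$
where $P$ is ample, $P^n<1$, and $E$ is effective and $h$-exceptional. We may assume that this holds on every fiber, with $H_t$ globally generated. Then $\vol(K_{W_t})<1$ for all $t$. On the other hand, plurigenera are birational invariants of regular projective varieties over $K$, and $\vol(K_X)=K_X^n\geq1$. Hence no $X$ belongs to $T$.

Next, suppose that $W$ is of general type. We use the notation of Lemma \ref{char0}. Fix a prime $\ell$ and divisors $G^{(1)},\ldots,G^{(\rho)}$ which span $N^1(W)_\Q$. We may assume the following:
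\begin{enumerate}
\item[(a)] The morphisms $W\to W_i\to V$ extend to morphisms of flat projective $T$-schemes with geometrically normal integral fibers, and they are birational on every fiber. On every fiber, $K_V$ is an ample $\Q$-Cartier divisor, and $K_W-f^*K_V$ is effective with support equal to the exceptional locus of $W\to W_i$, for each $i$.
\item[(b)] The divisors $G^{(j)}$ and the $\Q$-Cartier divisors $G^{(j)}_i$ extend. On every fiber, $G^{(j)}$ differs from the pullback of $G^{(j)}_i$ by a $\Q$-divisor which is exceptional over $W_i$.
\item[(c)] The divisors of Lemma \ref{char0}.2 extend and remain globally generated over $V$. Each divisorial extremal contraction $W_i\to W'_i$ over $V$ extends, together with its exceptional divisor $E$. On every fiber, $E$ is a nonzero exceptional $\Q$-Cartier divisor and $-E$ is ample over $W'_i$. Bases of $N^1(V)_\Q$ and $N^1(W'_i)_\Q$ extend.
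\item[(d)] The prime $\ell$ is invertible on $T$, and the second direct image of $\Q_\ell$ under the family extending $V$ is lisse.
\item[(e)] Each $W_i$ has a divisor $A_i$ such that $A_i$ and $A_i-K_{W_i}$ extend and are ample on every fiber.
\end{enumerate}

Let $G$ be a rational combination of the $G^{(j)}$. If $G_i$ is nef over $V$, it is numerically the sum of a nonnegative combination of the divisors of Lemma \ref{char0}.2 and a pullback from $V$. If $G_i$ is negative on the curves contracted by $W_i\to W'_i$, it is numerically the sum of a positive multiple of $E$ and a pullback from $W'_i$. In both cases, we use the base point free theorem to descend a relatively numerically trivial divisor. Since numerical equivalence is preserved by specialization, (c) shows that the alternative given by Lemma \ref{char0}.3 holds on every fiber.

Moreover, by (d) and the smooth and proper base change theorems, the second cohomology of every geometric fiber $W_{\overline t}$ is spanned by the classes of the $G^{(j)}_t$ and by classes pulled back from $V_{\overline t}$. Hence every divisor on $W_t$ has the same degree as some $\Q_\ell$-combination of the $G^{(j)}_t$ on all curves contracted by $f_t$. This is a system of linear equations with rational coefficients, so the combination can be chosen over $\Q$.

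Now let $X$ be birational to $W_t$ for some $t\in T(K)$. We will show that $X\simeq W_{i,t}$ for some $i$. By (e), this proves the proposition with $d=\max_iA_i^n$. From now on, we work over $K$ and omit the index $t$. Choose a normal projective variety $Z$ with birational morphisms $\alpha\colon Z\to X$ and $\beta\colon Z\to W$. Write $\beta_i\colon Z\to W_i$ and $\gamma\colon Z\to V$ for the induced morphisms. We use the negativity lemma (\cite[Lemma 3.39]{KM2}), whose proof works over any field: if $h$ is a projective birational morphism of normal varieties, $-B$ is $h$-nef, and $h_*B\geq0$, then $B\geq0$.

We first compare the canonical divisors. Write
$$K_Z=\alpha^*K_X+E_X=\gamma^*K_V+E_V$$
as Weil $\Q$-divisors. Since $X$ is regular, $E_X$ is effective, and its components are exactly the $\alpha$-exceptional prime divisors. Since $W$ is regular, (a) shows that $E_V$ is effective, and that its components are exactly the $\beta_i$-exceptional prime divisors, for each $i$. Both $K_X$ and $K_V$ are nef. Hence the negativity lemma for $\alpha$ and for $\gamma$ gives $E_X=E_V$. Thus $\alpha$ and $\beta_i$ have the same exceptional divisors, and $\alpha^*K_X=\gamma^*K_V$. In particular, every curve contracted by $\alpha$ is contracted by $\gamma$.

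Let $D$ be an ample divisor on $X$. Choose a rational combination $G$ of the $G^{(j)}$ which is numerically equivalent over $V$ to $\beta_*\alpha^*D$. Choose $i$ for this $G$ as in Lemma \ref{char0}.3. By (b), we have
\begin{equation}\label{compare}
\beta_i^*G_i\equiv_V\alpha^*D+B
\end{equation}
for a $\beta_i$-exceptional $\Q$-Cartier $\Q$-divisor $B$. Then $-B$ is $\beta_i$-nef, so $B\geq0$.

Suppose that $G_i$ is negative on the curves contracted by a divisorial contraction over $V$. These curves cover a divisor of $W_i$, while $\beta_i$ is an isomorphism outside a subset of $W_i$ of codimension at least $2$. Hence one of them has a strict transform $C\subset Z$ with $C\not\subset\Supp B$. By (\ref{compare}), we have $\beta_i^*G_i\cdot C\geq0$, which is a contradiction.

Therefore $G_i$ is nef over $V$. By (\ref{compare}), $B$ is $\alpha$-nef. Since $B$ is $\alpha$-exceptional, we obtain $B\leq0$, and hence $B=0$. Now (\ref{compare}) shows that every curve contracted by $\beta_i$ is contracted by $\alpha$. Thus $W_i\dashrightarrow X$ is a morphism. It has no exceptional divisor and $X$ is locally factorial, so it is an isomorphism.
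\end{proof}

\section{Examples}\label{eg}
In this section, we test the bounds and the assumptions of the main theorems. Let $p\geq5$ and $K=\F_p(t)$. Let $C$ be the regular projective model of the curve $y^2=x^p-t$. It has genus $(p-1)/2$. Its Jacobian ideal is the maximal ideal of the point $y=0$, which has degree $p$. Let $B$ be a smooth projective geometrically connected curve of genus $2$ over $K$.

\subsection*{(1): the linear bound is optimal}
Put $X=C\times B^{n-1}$. Then $X$ is regular and not smooth, and $K_X$ is ample. We have
$$K_X^n=2^{n-1}n!\,(p-3),\qquad\jac_{K_X}(X)=2^{n-1}(n-1)!\,p.$$
Hence neither the bound on $\jac_{K_X}(X)$ nor the bound on $p$ in Theorem \ref{intro1} can be replaced by a function of $K_X^n$ of sublinear growth.

\subsection*{(2): the condition on $A-K_X$ is needed}
The point at infinity of $C$ is $K$-rational. Thus, for every $p\geq5$, there is a regular non-smooth curve with an ample divisor of degree $1$.

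\subsection*{(3): the nefness of $K_X$ is needed}
Let $n\geq2$, and let $X$ be the blow-up of $B^n$ at a closed point whose residue field is inseparable over $K$. Then $X$ is regular and of general type, and $\vol(K_X)=2^nn!$ does not depend on $p$. Over $\oK$, the center is non-reduced, so it is locally defined by a regular sequence $f_1,\ldots,f_n$ with $f_1\in\fm^2$. The chart of $X_{\oK}$ given by the equations $f_j=u_jf_n$ $(1\leq j<n)$ is singular at the origin. Hence $X$ is not smooth.

\end{document}
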